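\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\title{The sharp threshold for uniqueness and regularization in Schr\"odinger equations with a logarithmic-type nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine how singular at vacuum a nonlinearity of logarithmic type may be before the Schr\"odinger equation loses uniqueness. For the defocusing equation $i\p_tu+\Delta u=u\,g(\ln|u|)$ on $\R^d$, $d\ge3$, smooth decaying solutions are unique, and are recovered by the usual $\ep$-regularization, if and only if the Osgood integral $\int^\infty dL/g'(-L)$ diverges. For $-u\,|\ln|u|^2|^p$ the condition reads $p\le2$. When it holds, we give an error estimate for the regularization. When it fails, each datum in a dense subset of $L^2$ generates a continuum of classical solutions. They have any prescribed finite order of smoothness and decay, vanish nowhere, and conserve mass, momentum and energy. They differ by a signal which arrives from spatial infinity in finite time through an infinite chain of resonant amplifiers.
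\end{abstract}

\section{Introduction}
This paper concerns a Schr\"odinger equation whose nonlinear potential is unbounded at vacuum,
\begin{equation}\label{NLS}
\left\{\begin{aligned}
&i\p_tu+\Delta u=\lambda f(u),\qquad f(z)=z\,g(\ln|z|),\qquad x\in\R^d,\quad t>0,\\
&u(0,x)=u_0(x),
\end{aligned}\right.
\end{equation}
where $\lambda\in\R\setminus\{0\}$ and $f(0)=0$. The choice $g(y)=2y$ gives the logarithmic Schr\"odinger equation (LogSE) of \cite{BM}. Higher powers of the logarithm have been proposed as models for flat-top solitons \cite{Sus}. We always assume that $g\in C^\infty(\R;\R)$, that $g'$ is bounded on $[-1,\infty)$, and that $\kappa(L):=g'(-L)$ satisfies
\begin{equation}\label{G}
\kappa>0,\qquad \kappa'\ge0,\qquad |\kappa^{(j)}(L)|\le C_jL^{-j}\kappa(L),\qquad L\ge1,\quad j\ge1.
\end{equation}
In particular $\kappa(cL)\le c^{C_1}\kappa(L)$ for $c\ge1$. The sign $\lambda>0$ is defocusing at small amplitude. The main example is
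\begin{equation}\label{model}
f(z)=-z\,\big|\ln|z|^2\big|^p\quad\text{for }|z|\le1/e,\qquad \kappa(L)=2p(2L)^{p-1},\qquad p\ge1.
\end{equation}
Regular solutions of \eqref{NLS} conserve the mass, the momentum and the energy,
\[
\int|u|^2dx,\qquad \IM\int\bar u\,\nabla u\,dx,\qquad
\int\Big(|\nabla u|^2+\lambda\int_0^{|u|^2}g(\tfrac12\ln s)\,ds\Big)dx .
\]

Since $f$ is not Lipschitz continuous at the origin, the standard Cauchy theory does not apply. For the LogSE, Cazenave and Haraux \cite{CH} obtained uniqueness from a cancellation in the $L^2$ estimate, which depends on the boundedness of $g'$. The same cancellation underlies the later theory \cite{CG,CHO,Hay,HO}. It is also the basis of the numerical analysis. Bao, Carles, Su and Tang \cite{BCST} replaced $\ln|u|$ by $\ln(\ep+|u|)$, proved that the regularized solutions converge as $\ep\to0$, and estimated the error of a finite difference scheme. Regularized methods have since been applied to more singular nonlinearities \cite{BFM,Sus}. This raises the question of how far beyond the logarithm such an equation determines its solution, and how far regularization can be trusted to find it.

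The natural candidate for an answer is the Osgood condition
\begin{equation}\label{O}
\int_1^\infty\frac{dL}{\kappa(L)}=\infty,
\end{equation}
because the argument of \cite{CH} allows a perturbation of size $e^{-L}$ to grow at the rate $\kappa(L)$. It is not clear that this rate can be sustained. Defocusing plane waves are stable, and dispersion carries a perturbation away from the place where it grows. For linear transport equations the Osgood condition has recently been shown to be sharp \cite{CK,LLT}, but there the coefficient is chosen freely, whereas here it is produced by the solution. The non-uniqueness results of \cite{Christ,Peng} for the cubic equation concern very rough solutions, and have a different origin.

Our aim is to prove that, for $\lambda>0$ and $d\ge3$, condition \eqref{O} is \emph{necessary and sufficient} for uniqueness, even among classical, decaying, nowhere vanishing solutions (Theorem \ref{main} and Corollary \ref{cor}). The result applies to every $g$ satisfying the assumptions above. In \eqref{model} the threshold is $p=2$.

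The construction starts from a decaying background with a sequence of deep holes going to infinity. A fast wave packet, the pump, crosses each hole, and is strong relative to the background only there. A much weaker packet, the signal, meets the $m$th pump in the $m$th hole. A four-wave resonance amplifies it, lowers its frequency and sends it to the $(m-1)$st hole. This takes a time of order $1/\kappa(cm)$, which is summable exactly when \eqref{O} fails. A signal which is absent at $t=0$ can then be present at every positive time.

Several ingredients come from earlier work. Non-uniqueness through a cascade from infinite frequency appears in \cite{Christ}, and for the Navier--Stokes equations in \cite{CP,CDP}. Resonant rectangles are used in \cite{CKSTT,CDS}, and our expansions are those of nonlinear geometric optics \cite{JMR,CDS}. Overcoming a crude growth estimate by an approximation of very high order is an idea of Grenier \cite{Gre}.

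Section \ref{sec2} treats the regularized equation and the sufficiency of \eqref{O}. Section \ref{sec3} states and proves the main result, and Section \ref{sec4} lists the cases left open.

We write $\|\cdot\|$ for the $L^2(\R^d)$ norm, $\jx=(1+|x|^2)^{1/2}$, and $\Sigma^s$ for the space with norm $\sum_{|\beta|+|\gamma|\le s}\|x^\beta\p^\gamma u\|$. The real differential of $f$ is $f'(z)w=\p f(z)w+\bar\p f(z)\bar w$, where
\[
\p f(z)=g(\ln|z|)+\tfrac12g'(\ln|z|),\qquad \bar\p f(z)=\tfrac12g'(\ln|z|)\,z/\bar z .
\]
The notation $A\lesssim B$ means $A\le CB$, with $C$ independent of $\ep$, of $(t,x)$ and of the index $m$ used in Section \ref{sec3}.

\section{The regularized equation}\label{sec2}
Following \cite{BCST}, for $0<\ep\le1/e$ we consider
\begin{equation}\label{RNLS}
i\p_tu^\ep+\Delta u^\ep=\lambda f_\ep(u^\ep),\qquad u^\ep(0)=u_0,\qquad f_\ep(z)=z\,g(\ln(\ep+|z|)),
\end{equation}
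and we put $f_0=f$. In this section $d\ge1$, $\lambda$ has either sign, and $\eta=1/(4d)$.

\subsection{The Cauchy problem}
The function $f_\ep$ is locally Lipschitz, and its derivative grows more slowly than any power. For $u_0\in\Sigma^1$, the standard theory \cite{Caz} therefore gives a unique global solution $u^\ep\in C(\R;\Sigma^1)$, which conserves its mass and energy. Uniformly in $\ep$, the potential energy density is $O(|u^\ep|^{2-4\eta}+|u^\ep|^{2+4\eta})$. At fixed mass, the H\"older and Gagliardo--Nirenberg inequalities give
\begin{equation}\label{weight}
\int|u|^{2-4\eta}dx\lesssim\|xu\|^{1/2},\qquad \int|u|^{2+4\eta}dx\lesssim\|\nabla u\|^{1/2}.
\end{equation}
Hence $\|\nabla u^\ep\|^2\lesssim1+\|xu^\ep\|^{1/2}$. Since $\frac d{dt}\|xu^\ep\|\le2\|\nabla u^\ep\|$, the family $u^\ep$ is bounded in $L^\infty(0,T;\Sigma^1)$ for every $T$.

\subsection{Convergence under the Osgood condition}
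The following result combines the argument of \cite{CH,BCST} with Osgood's lemma.

\begin{theorem}\label{pos}
Assume \eqref{O}, and let $u_0\in\Sigma^1$. For every $T>0$, \eqref{NLS} has a unique solution $u\in L^\infty(0,T;\Sigma^1)$. There is $C>0$ such that, for small $\ep$,
\begin{equation}\label{rate}
\|u^\ep-u\|_{L^\infty(0,T;L^2)}\le e^{-L_\ep},\qquad\text{where}\quad
\int_{L_\ep}^{\eta\ln(1/\ep)}\frac{dL}{\kappa(L)}=CT .
\end{equation}
In particular $L_\ep\to\infty$ as $\ep\to0$.
\end{theorem}

\begin{proof}
Let $0\le\ep\le\delta\le1/e$ with $\delta>0$. If $0<|z_2|\le|z_1|$, then
\[
\big|g(\ln(\delta+|z_1|))-g(\ln(\delta+|z_2|))\big|\lesssim\kappa(\ln\tfrac1\delta)\frac{|z_1-z_2|}{|z_2|},
\]
and $|\IM(z_1\bar z_2)|\le|z_2||z_1-z_2|$. Therefore, for all $z_1,z_2$,
\[
\big|\IM\big((f_\delta(z_1)-f_\delta(z_2))(\bar z_1-\bar z_2)\big)\big|\lesssim\kappa(\ln\tfrac1\delta)|z_1-z_2|^2 .
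\]
Moreover
\[
|f_\ep(z)-f_\delta(z)|\lesssim|z|(1+|z|^{-\eta})\ln(1+\delta/|z|)\lesssim\delta^\eta(|z|+|z|^{1-2\eta}).
\]
Let $w$ be either $u^{\ep'}$ with $\ep'\le\ep$, or a solution of \eqref{NLS} in $L^\infty(0,T;\Sigma^1)$. Put $y=\|u^\ep-w\|+\ep^\eta$. Replacing both nonlinearities by $f_\delta$ and using \eqref{weight}, we find
\[
y'\lesssim\kappa(\ln\tfrac1\delta)\,y+\delta^\eta,\qquad \ep\le\delta\le1/e .
\]
As long as $y\le1/e$ we may take $\delta=y^{1/\eta}$, which gives $y'\le C\kappa(\ln\frac1y)y$. Integration yields \eqref{rate} with $w$ in place of $u$. Thus $u^\ep$ is a Cauchy family in $C([0,T];L^2)$. Its limit solves \eqref{NLS}, and coincides with every solution in the stated class.
\end{proof}

\begin{remark}
For \eqref{model}, the bound \eqref{rate} is $\ep^{\eta-o(1)}$ if $p<2$, and $\ep^{\eta e^{-CT}}$ if $p=2$. We have not optimized $\eta$.
\end{remark}

\section{Non-uniqueness beyond the Osgood condition}\label{sec3}
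\subsection{Main results}
\begin{theorem}[\textbf{Main result}]\label{main}
Let $d\ge3$ and $\lambda>0$, and assume that \eqref{O} fails. For every integer $r\ge d+3$ there is a set of data $u_0\in\Sigma^r$, dense in $L^2(\R^d)$, with the following property. For each such $u_0$ there exist $T>0$ and classical solutions
\[
u_\tau\in C([0,T];\Sigma^r),\qquad \tau\in[0,1],
\]
of \eqref{NLS}, all with datum $u_0$. They vanish nowhere and conserve mass, momentum and energy. If $\tau\ne\tau'$, then $u_\tau$ and $u_{\tau'}$ do not coincide on any interval $[0,t]$ with $t>0$.
\end{theorem}

At most one of these solutions can be the limit of $u^\ep$. Together with Theorem \ref{pos}, this gives the announced criterion.

\begin{corollary}\label{cor}
Let $d\ge3$, $\lambda>0$ and $r\ge d+3$. The following are equivalent.

{\rm(i)} The Osgood condition \eqref{O} holds.

{\rm(ii)} Solutions of \eqref{NLS} in $C([0,T];\Sigma^r)$ are unique, for all data and all $T$.

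{\rm(iii)} Every such solution is the limit in $C([0,T];L^2)$ of the solutions of \eqref{RNLS}.

\noindent For the nonlinearity \eqref{model}, they hold if and only if $p\le2$.
\end{corollary}

The rest of this section proves Theorem \ref{main}. We absorb $\lambda$ into $g$ and work in $[0,1]\times\R^d$.

\subsection{A chain of wave packets}
Let $q$ be a large number depending only on $d$, and define
\[
b=r+d,\qquad h=b+\tfrac32,\qquad \sigma=h+1,\qquad D=q^8,\qquad \tfrac12\sinh(\ell/8)=q^\sigma .
\]
Let $e_m$ run periodically through the first three coordinate vectors, so that $e_{m+3}=e_m$. The remaining coordinates, if any, are denoted by $x'$ and measured in the maximum norm. For $m\ge1$ set
\begin{gather*}
k_m=q^m,\quad \xi_m=k_me_m,\quad \rho_m=k_m^{-h},\quad \kappa_m=\kappa(\ln(1/\rho_m)),\quad \ell_m=\ell/\kappa_m,\\
t_m=D\sum_{j\ge m}\ell_j,\qquad R_m=2Dk_m\ell_m,\qquad X_m=-\sum_{1\le j<m}R_je_j .
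\end{gather*}
The times $t_m$ are finite, and decrease to $0$, because \eqref{O} fails. A packet of frequency $\xi_m$ which leaves $X_{m+1}$ at time $t_{m+1}$ reaches $X_m$ at time $t_m$. Put
\[
\bar t_m=(t_m+t_{m+1})/2,\qquad I_m=[\bar t_m,\bar t_{m-1}).
\]

By \eqref{G}, $\kappa_m$ grows at most polynomially in $m$, and $\kappa_{m+1}/\kappa_m\to1$. We only use indices $m\ge m_0-3$, with $m_0$ large. For these we have $t_m\le1$, $\ell_m\le\ell_{m-1}\le1.1\,\ell_m$, and
\begin{equation}\label{X}
X_m\cdot e_{m-j}=-R_{m-j}\big(1+O(q^{-3})\big),\qquad j=1,2,3 .
\end{equation}

Introduce the affine functions
\[
y_m=\frac{(x-X_{m+1})\cdot e_m}{2k_m},\qquad \alpha_m=y_m-(t-t_{m+1}),\qquad \omega_m=\alpha_m+y_{m-1}.
\]
The functions $y_{m-1},y_{m-2},y_{m-3}$ vanish at $X_m$, and
\begin{equation}\label{id}
t-t_m=q^{-3}y_{m-3}-\alpha_m=\omega_m-\alpha_m-\alpha_{m-1},\qquad
\omega_m=\alpha_{m-1}+q^{-3}y_{m-3}.
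\end{equation}
The \emph{pump tube} of level $m>m_0$ is
\[
\cP_m=\{|\alpha_m|\le5\ell_m,\ |\alpha_{m-1}|\le5\ell_{m-1},\ |y_{m-2}|\le5\ell_m,\ |x'|\le5k_m\ell_m\}.
\]
The \emph{signal tube} $\cS_m$ of level $m\ge m_0$ is defined by
\begin{gather*}
t\ge t_{m+1}-25\ell_{m+1},\quad |\alpha_m|\le5\ell_m,\quad |\omega_m|\le10\ell_m,\quad |\omega_{m+1}|\le10\ell_{m+1},\\
|x'|\le5k_{m+1}\ell_{m+1},\qquad\text{and}\quad |y_{m-1}|\le5\ell_{m+1}\ \text{ if }t<\bar t_m .
\end{gather*}
These closed sets are invariant under forward motion with the velocities $2(\xi_m+\xi_{m-1})$ and $2\xi_m$, respectively. Each lies within distance $O(q^{-7}R_m)$ of the line through $(t_m,X_m)$ with that velocity. Finally, $Q_m$ denotes the ball of center $X_m$ and radius $q^{-5}R_m$.

\begin{lemma}\label{geo}
{\rm(i)} On the tubes of level $m$, $|x|$ is comparable to $k_m|t-t_m|+R_{m-1}$. In particular $|x|=k_m^{1+o(1)}$ there.

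{\rm(ii)} The three pairwise intersections of $\cP_m,\cS_m,\cS_{m-1}$ are one and the same set $\cG_m$. On it, $|t-t_m|\le25\ell_m$ and $|x-X_m|=O(q^{-7}R_m)$. All other pairs of tubes are disjoint.

{\rm(iii)} The cylinder $[0,1]\times Q_m$ meets only $\cP_m,\cS_m,\cS_{m-1}$, and only for $t\in I_m$.
\end{lemma}

\begin{proof}
The implicit constants in this proof do not depend on $q$. Part (i) follows from \eqref{X} by considering the coordinates along $e_m$ and $e_{m-1}$.

(ii) On each of the three intersections, $|\alpha_m|\le5\ell_m$, $|\alpha_{m-1}|\le5\ell_{m-1}$ and $|\omega_m|\le10\ell_m$. So $|t-t_m|\le25\ell_m$ by \eqref{id}. It follows that $|y_{m-2}|\le5\ell_m$ and $|x'|\le5k_m\ell_m$, since $\cP_m$ and $\cS_{m-1}$ both impose these bounds at such times. Then
\[
|\omega_{m-1}|=|\alpha_{m-1}+y_{m-2}|\le10\ell_{m-1},\qquad
|\omega_{m+1}|=|\alpha_m+q^{-3}y_{m-2}|\le10\ell_{m+1},
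\]
and the point belongs to all three tubes.

At a common point of $\cP_{m-1}$ and a tube of level $m$, \eqref{id} gives $|t-t_m|\le6\ell_m$. Then $|y_{m-2}|=|\alpha_{m-2}+t-t_{m-1}|\ge D\ell_m/2$. This is impossible, because $|y_{m-2}|\le15q^3\ell_m$ on the tubes of level $m$. If $n\le m-2$, then by (i),
\begin{align*}
|x|&\lesssim k_n|t-t_m|+(m-n)R_n&&\text{at level }n,\\
|x|&\gtrsim k_m|t-t_m|+(q/2)^{m-n-1}R_n&&\text{at level }m .
\end{align*}
These bounds are incompatible for large $q$.

(iii) Tubes of level $n>m$ miss $Q_m$ by (i). On a tube of level $n\le m-2$ we have $|x\cdot e_{n+1}|\lesssim R_{n-2}$, while \eqref{X} gives $|x\cdot e_{n+1}|\ge R_{n+1}/2$ on $Q_m$. Next, on $Q_m$,
\[
|y_{m-1}|+|y_{m-2}|+q^{-3}|y_{m-3}|\lesssim q^{-3}D\ell_m .
\]
This excludes $\cP_{m-1}$, on which $y_{m-1}-y_{m-2}=D\ell_{m-1}+O(\ell_m)$. On the three remaining tubes, it gives $|t-t_m|\lesssim q^{-3}D\ell_m$, so that $t\in I_m$.
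\end{proof}

Fix a smooth $\chi_0:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-\frac32,\frac32]$. In any dimension, put $\chi(x)=\prod_j\chi_0(x_j)$. The background amplitude $\rho(x)$ is defined by
\[
\ln\rho=-b\ln q\,\Big(1+\sum_{m\ge1}\big(1-\chi(10x/R_m)\big)\Big)
-\frac32\sum_{m>m_0}\ln k_m\;\chi\big(q^6(x-X_m)/R_m\big).
\]
The second sum creates a \emph{hole} inside each $Q_m$. Outside the holes, $\rho=|x|^{-b+o(1)}$. On $Q_m$ the first term equals $-b\ln k_m$. Hence $\rho\ge\rho_m$ on $Q_m$, with equality when $|x-X_m|\le q^{-6}R_m$, and in particular on $\cG_m$. We also have
\begin{equation}\label{lane}
\text{on }\cS_m,\ \rho\text{ is a function of }y_m\text{ alone.}
\end{equation}
Indeed, on $\cS_m$ the cutoff $\chi(10x/R_n)$ vanishes for $n<m$, by \eqref{X}. For $n\ge m$, its factors transverse to $e_m$ equal $1$. The same is true of the cutoffs of the holes $m$ and $m+1$, and no other hole is met.

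\subsection{Approximate solutions}
We look for approximate solutions of the form
\begin{equation}\label{subst}
A(t,x,\theta),\qquad \theta=(\theta_m)_{m\ge m_0},\qquad \theta_m=\xi_m\cdot x-k_m^2t .
\end{equation}
Write $\vartheta_m=\theta_m+\theta_{m-1}$. A \emph{profile} is a smooth function $A$, $2\pi$-periodic in each $\theta_m$, whose dependence on $\theta$ is restricted as follows. Outside the tubes it does not depend on $\theta$. At points of $\cG_m$ it depends only on $(\theta_m,\theta_{m-1})$. At points lying in a single tube, $\cS_m$ or $\cP_m$, it depends only on $\theta_m$ or $\vartheta_m$, respectively. By Lemma \ref{geo}, profiles are stable under differentiation and pointwise operations. The Fourier coefficients of $e^{i\theta_m}$ and $e^{i\vartheta_m}$ are supported in $\cS_m$ and $\cP_m$.

We say that a profile belongs to $S^\nu$ if, for all indices and all $\delta>0$,
\[
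|\p_t^j\p_x^\beta\p_\theta^\gamma A|\le C_{j,\beta,\gamma,\delta}\jx^{\nu-|\beta|+\delta}.
\]
Powers of $m$ are thus harmless on the tubes of level $m$. We have $\ln\rho\in S^0$, $\rho\in S^{-b}$ and $1/\rho\in S^h$.

The residual of \eqref{subst} in \eqref{NLS} is obtained by substituting the phases in
\begin{gather*}
\cR(A)=\cD A+i\cT A+\Delta_xA-f(A),\\
\cT=\p_t-2i\sum_m\xi_m\cdot\nabla_x\p_{\theta_m},\qquad
\cD e^{ij\cdot\theta}=-\sum_m(j_m^2-j_m)k_m^2\,e^{ij\cdot\theta}.
\end{gather*}
Here we used $\xi_m\perp\xi_{m-1}$. The kernel of $\cD$ consists of the harmonics $1$, $e^{i\theta_m}$ and $e^{i\vartheta_m}$. Let $\Pi$ be the Fourier projection onto them. By Lemma \ref{geo}(i), $\cT$ preserves $S^\nu$, while $\Delta_x$ and $\cD^{-1}(1-\Pi)$ map $S^\nu$ to $S^{\nu-2}$.

For $0\le P\le\rho/2$, let $w=\rho+Pe^{i\vartheta}$. Denoting by $[\,\cdot\,]$ the mean in $\vartheta$, define
\[
\rho V_0=[f(w)],\quad PV_1=[f(w)e^{-i\vartheta}],\quad V_2=[\p f(w)],\quad W=[\bar\p f(w)e^{-i\vartheta}].
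\]
These are real smooth functions of $(\ln\rho,P/\rho)$, and their derivatives grow at most polynomially in $L=\ln(1/\rho)$. We have $V_j=g(\ln\rho)+O(\kappa(L))$. Since $[(w/\bar w)e^{-i\vartheta}]=P/\rho$, \eqref{G} gives
\begin{equation}\label{W}
W(\rho,0)=0,\qquad \p_PW=\frac{\kappa(L)}{2\rho}\big(1+O(1/L)\big).
\end{equation}

The pumps are slabs with thin edges. Put $\zeta_m=4\alpha_m+\alpha_{m-1}$ and
\[
P_m=\frac{\rho_m}2\,\pi_m\Big(\frac{\zeta_m}{\ell_m}\Big)\chi_0\Big(\frac{\alpha_{m-1}}{3\ell_m}\Big)\chi_0\Big(\frac{y_{m-2}}{3\ell_m}\Big)\chi\Big(\frac{x'}{3k_m\ell_m}\Big).
\]
Here $0\le\pi_m\le1$ is supported in $[0,1]$, equals $1$ on $[m^{-2},1-m^{-2}]$, and has derivatives $\pi_m^{(j)}=O(m^{2j})$. Then $P_m$ is supported in $\cP_m$, and $P=\sum P_m\in S^{-h}$ satisfies $P\le\rho/2$. From now on $V_j$ is evaluated at $(\rho,P)$. The leading profile is
\[
A^0=\rho e^{i\phi}+\sum_{m>m_0}P_me^{i\phi_m}e^{i\vartheta_m},
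\]
where
\[
\phi=-\int_0^tV_0\,ds,\qquad \big(\p_t+2(\xi_m+\xi_{m-1})\cdot\nabla\big)\phi_m=-V_1\quad\text{on }\cP_m .
\]
The value of $\phi_m$ at $t=t_m$ will be an affine function of $(\alpha_m,\alpha_{m-1},y_{m-2})$, with coefficients of polynomial size in $m$. All these phases then satisfy the estimates of $S^0$, and $i\cT A^0=\Pi f(A^0)$.

The linearized operator $i\cT-\Pi f'(A^0)$ acts separately on the harmonics $1,e^{i\vartheta_m}$ and on the \emph{signals} $a=\sum a_me^{i\theta_m}$. For signals it leads to the system
\begin{equation}\label{sig}
i(\p_t+2\xi_m\cdot\nabla)a_m=V_2a_m+\mu_m\bar a_{m-1}+\mu_{m+1}\bar a_{m+1}+F_m,
\end{equation}
where $\mu_m=W(\rho,P_m)e^{i(\phi+\phi_m)}$, $\mu_{m_0}=0$, and $a_m,F_m$ are supported in $\cS_m$.

\begin{lemma}[The amplifier chain]\label{chain}
The phases $\phi_m$ can be chosen so that the following holds.

{\rm(i)} If $\sum F_me^{i\theta_m}\in S^\nu$ with $\nu<-\sigma$, then \eqref{sig} has a solution $a\in S^\nu$, which depends linearly on $F$.

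{\rm(ii)} For $F=0$ there is a solution $a^*\in S^{-\sigma}$ such that $|a_m^*(\bar t_m,x_m)|=k_m^{-\sigma+o(1)}$, where $x_m=(X_m+X_{m+1})/2$.
\end{lemma}

\begin{proof}
\emph{Step 1. An upper bound for the gain.} By Lemma \ref{geo}(ii), forward evolution under \eqref{sig} preserves the support conditions. During $I_m$ only $a_m$ and $a_{m-1}$ are coupled. They are coupled only in $\cG_m\cap\{0\le\zeta_m\le\ell_m\}$, and $a_{m-1}(\bar t_m)=0$. By \eqref{W}, on $\cG_m$,
\[
|\mu_m|\le\mu_m^*:=W(\rho_m,\rho_m/2)=\kappa_m\big(\tfrac14+o(1)\big).
\]
Along the characteristics of $a_m$ and $a_{m-1}$, the function $\zeta_m$ decreases at the rates $1$ and $4$, respectively. Let $B_m=\sup|a_m(\bar t_m)|$, and suppose first that $F=0$. Since $V_2$ is real, comparison in the integral equations for the moduli gives, on $I_m$,
\begin{equation}\label{cosh}
|a_m|\le B_m\cosh(\mu_m^*s/2),\qquad |a_{m-1}|\le\tfrac12B_m\sinh(\mu_m^*s/2),
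\end{equation}
where $s=\min\{\ell_m,(\ell_m-\zeta_m)_+\}$. For general $F$, we use $\kappa_m|I_m|\le2D\ell$ and Gronwall's lemma to obtain
\begin{equation}\label{gain}
B_{m-1}\le\Gamma_mB_m+C\sup(|F_m|+|F_{m-1}|),\qquad
\Gamma_m=\tfrac12\sinh(\mu_m^*\ell_m/2)\to q^\sigma .
\end{equation}
The supremum of $a_m$ over all times is controlled in the same way by $B_m$, $B_{m+1}$ and the neighboring sources.

\emph{Step 2. Proof of {\rm(i)}.} Keep only the sources with $m\le n$, and solve forward from zero. Since $\nu<-\sigma$, iteration of \eqref{gain} gives $\sup|a_m|\le C_\delta k_m^{\nu+\delta}$, uniformly in $n$. The derivative $\p_x^\beta a$ solves the same system. By induction on $|\beta|$, its sources are $O(k_m^{\nu-|\beta|+\delta})$, so it obeys this bound too. Time derivatives are read from the equation. The same estimates, applied to differences, show that the solutions converge as $n\to\infty$.

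\emph{Step 3. Nested cores.} We now show that the gain $\Gamma_m$ is almost attained on
\[
\cC_m=\{|\alpha_m|\le\ell_{m+1},\ |\omega_{m+1}|\le\ell_{m+1},\ |y_{m-1}|\le2\ell_{m+1},\ |x'|\le k_{m+1}\ell_{m+1}\}.
\]
The values of $a_{m-1}(\bar t_{m-1})$ on $\cC_{m-1}$ are determined along backward broken characteristics. These start with velocity $2\xi_{m-1}$, and may switch between $2\xi_{m-1}$ and $2\xi_m$ inside the slab $0\le\zeta_m\le\ell_m$. Along them $\omega_m$, $y_{m-2}$ and $x'$ are constant. They enter the slab at $\zeta_m=0$, where $|\alpha_m|=|\alpha_{m-1}|/4\le\ell_m/4$. Inside it, $\alpha_m$ and $\alpha_{m-1}$ increase, by at most $\ell_m/4$ and $\ell_m$. So in the slab they satisfy
\[
|\alpha_m|\le\ell_m/2,\qquad |\alpha_{m-1}|\le2\ell_m,\qquad |y_{m-2}|\le2\ell_m,\qquad |x'|\le k_m\ell_m .
\]
Let $\mathcal K_m$ be the part of the slab which they sweep. On $\mathcal K_m$ the last three cutoffs in $P_m$ equal $1$. Moreover $|y_{m-1}|=|\omega_m-\alpha_m|\le\frac32\ell_m$ and $|\omega_{m+1}|\le\ell_{m+1}$ there. Hence the paths which leave the slab with velocity $2\xi_m$ end in $\cC_m$.

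\emph{Step 4. Phase matching.} Define $\psi_m$ on $\cS_m$ by
\[
(\p_t+2\xi_m\cdot\nabla)\psi_m=-V_2,\qquad \psi_m=\varsigma_my_{m-2}\quad\text{on }\{y_m=D\ell_m/2\},
\]
with a constant $\varsigma_m$ to be chosen. Consider the points of $\mathcal K_m$ outside the two edge layers of $\pi_m$. We claim that there each of
\[
\phi,\qquad \phi_m-\phi_m|_{t=t_m},\qquad \psi_m-\varsigma_my_{m-2},\qquad \psi_{m-1}-\varsigma_{m-1}y_{m-3}
\]
is an affine function of $(t,\alpha_m,\alpha_{m-1})$, up to $O(m^{-2})$. Here $\phi_m|_{t=t_m}$ is extended as a constant along the pump characteristics.

Indeed, each of them is an integral of some $-V_j$ along a straight line. For $\psi_m$, the integral of $V_2(\rho,0)$ depends only on $y_m$, by \eqref{lane}, and it is affine in $y_m$ where $\rho=\rho_m$. The pump adds a constant multiple of the time spent in the slab, which is affine in $\zeta_m$. The edges contribute an error $O(\kappa_mm^{-2}\ell_m)=O(m^{-2})$. The same reasoning applies to $\psi_{m-1}$. It also applies to $\phi$: at fixed $x\in Q_m$ only the $m$th pump is met, and $\alpha_{m-1}$ changes by at most $\ell_m/5$ while the slab passes. Finally, $V_1=V_1(\rho_m,\rho_m/2)$ along the relevant pump characteristics. The coefficients of the affine functions have polynomial size in $m$, and they do not depend on the choices still to be made.

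By \eqref{id} we can replace $t-t_m$ by $q^{-3}y_{m-3}-\alpha_m$. We first choose every $\varsigma_{m-1}$ so as to cancel the term in $y_{m-3}$ in $\phi+\phi_m-\psi_m-\psi_{m-1}$. We then choose $\phi_m|_{t=t_m}$ so as to cancel the remaining affine terms. Thus, at the points considered,
\begin{equation}\label{match}
\phi+\phi_m-\psi_m-\psi_{m-1}=O(m^{-2}).
\end{equation}

\emph{Step 5. Proof of {\rm(ii)}.} Put $\tilde a_m=e^{-i\psi_m}a_m$. These functions solve \eqref{sig} with $V_2=0$ and with $\mu_me^{-i(\psi_m+\psi_{m-1})}$ in place of $\mu_m$. By \eqref{match}, the difference between this coefficient and $\mu_m^*$ has an $O(m^{-2})$ integral along every broken characteristic in $\mathcal K_m$. With the constant coefficient $\mu_m^*$ and a constant input $z$, the solution in the slab is
\[
\tilde a_m=z\cosh(\mu_m^*s/2),\qquad \tilde a_{m-1}=-\tfrac i2\bar z\sinh(\mu_m^*s/2).
\]
Suppose that $|\tilde a_m(\bar t_m)-z|\le\delta$ on $\cC_m$. We apply Duhamel's formula to the constant part of the input, and \eqref{cosh} to the remainder. By Step 3, this gives
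\begin{equation}\label{transfer}
|\tilde a_{m-1}(\bar t_{m-1})+i\Gamma_m\bar z|\le\Gamma_m\big(\delta+Cm^{-2}|z|\big)\quad\text{on }\cC_{m-1}.
\end{equation}

Let $G_m=\prod_{m_0<j\le m}\Gamma_j=k_m^{\sigma+o(1)}$. Solve the homogeneous system for $t\ge\bar t_n$, with a single nonzero datum $\tilde a_n(\bar t_n)$. We take it to be $G_n^{-1}$ times a cutoff with values in $[0,1]$, equal to $1$ on $\cC_n$ and supported in the set obtained by multiplying the bounds defining $\cC_n$ by $3/2$. By \eqref{gain} and \eqref{transfer}, for $m\le n$,
\[
B_m\le G_m^{-1},\qquad |a_m(\bar t_m)|\ge G_m^{-1}\Big(1-C\sum_{j>m}j^{-2}\Big)\quad\text{on }\cC_m .
\]
For $|\beta|\ge1$, the derivatives $\p_x^\beta a_m$ are $O(k_m^{-\sigma-|\beta|+\delta})$ uniformly in $n$. This follows from the induction of Step 2, which applies because $-\sigma-|\beta|<-\sigma$. A subsequence converges as $n\to\infty$ to the required solution, since $(\bar t_m,x_m)\in\cC_m$.
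\end{proof}

\begin{lemma}[Residual of infinite order]\label{wkb}
There are profiles $A_\tau$, $\tau\in[0,1]$, which coincide at $t=0$ and satisfy, uniformly in $\tau$,
\begin{gather*}
\cR(A_\tau)\in\bigcap_\nu S^\nu,\qquad A_\tau-A^0\in S^{-h-1/2},\qquad |A_\tau-A^0|\le\rho/4,\\
A_\tau-A_{\tau'}-(\tau-\tau')a^*\in S^{-\sigma-1/2}.
\end{gather*}
\end{lemma}

\begin{proof}
We first invert $i\cT-\Pi f'(A^0)$ on the harmonics $1$ and $e^{i\vartheta_m}$. Write the unknown as $e^{i\phi}w_0+\sum e^{i\phi_m}w_me^{i\vartheta_m}$, and let $\cT_j$ be the transport operator of the harmonic with amplitude $w_j$. Differentiation of $\rho V_0$ and $PV_1$ shows that the system has the form
\[
i\cT_jw_j=\sum_lM_{jl}\RE w_l+F_j .
\]
The coefficients are real and satisfy the estimates of $S^0$. They are the functions $\rho\p_\rho V_0$, $\rho\p_PV_0$, $P\p_\rho V_1$ and $P\p_PV_1$. The system is triangular: we solve $\cT_j\RE w_j=\IM F_j$, and then the equations for $\IM w_j$, with zero initial data. Sources in $S^\nu$ give a solution in $S^\nu$, for every $\nu$.

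Next we describe a correction step. Suppose that
\[
A-A^0\in S^{-h-1/2},\qquad \cR(A)\in S^\nu,\qquad \nu\le-h-\tfrac12,
\]
and that $\delta_1=\Pi\delta_1\in S^\nu$ solves $i\cT\delta_1-\Pi f'(A^0)\delta_1=-\Pi\cR(A)$. Put
\[
\delta_2=\cD^{-1}(1-\Pi)\big(f'(A^0)\delta_1-\cR(A)\big)\in S^{\nu-2},\qquad \delta=\delta_1+\delta_2 .
\]
Then
\begin{equation}\label{step}
\cR(A+\delta)=i\cT\delta_2+\Delta_x\delta-\big(f(A+\delta)-f(A)-f'(A^0)\delta_1\big)\in S^{\nu-1/2}.
\end{equation}
Indeed, $f'\in S^0$ and $f''\in S^h$ when evaluated on profiles within distance $\rho/4$ of $A^0$.

To stay within that distance, we multiply each correction by $1-\chi(x/R)$ before adding it. This changes the residual only on a compact set. If $R$ is large, the $j$th correction is at most $2^{-j-2}\rho$ in modulus, and its first $j$ seminorms in $S^{\nu+1/4}$ are at most $2^{-j}$.

We start from $\cR(A^0)=\Delta_xA^0-(1-\Pi)f(A^0)$. Here $\Delta_xA^0\in S^{-b-2}=S^{-h-1/2}$ and $(1-\Pi)f(A^0)\in S^{-h}$. Adding $\cD^{-1}(1-\Pi)f(A^0)$ to $A^0$ therefore leaves a residual in $S^{-h-1/2}$. So far the profile depends on $\theta$ only through the $\vartheta_m$. The correction step preserves this property and requires no signal component. We repeat it until the residual lies in $S^{-\sigma-1/2}$.

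At this point we add
\[
\tau a^*+\tau\cD^{-1}(1-\Pi)f'(A^0)a^* .
\]
By the computation \eqref{step} with $\nu=-\sigma$, the residual remains in $S^{-\sigma-1/2}$. From now on $\nu<-\sigma$, so Lemma \ref{chain}(i) allows us to repeat the correction step indefinitely. We use the same cutoffs for all $\tau$. The sum $A_\tau$ of the resulting series has the stated bounds.

The tubes $\cS_m$ form a locally finite family of closed sets which avoid $\{t=0\}$. Hence all signal components vanish near $\{t=0\}$. The other components are obtained by local operations and by transport from $t=0$. By induction, each correction is independent of $\tau$ in a neighborhood of $\{t=0\}$.
\end{proof}

Let $\Psi\in C_c^\infty(\R^d;\mathbb C)$ be arbitrary. Define $U=U_\tau$ by substituting the phases \eqref{subst} in $e^{\Psi(x)}A_\tau$. For every $\delta>0$,
\begin{equation}\label{U}
\rho\lesssim|U|,\qquad |\p_x^\beta U|\lesssim\rho\jx^{|\beta|+\delta}.
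\end{equation}
In particular $U\in C([0,1];\Sigma^r)$. The residual $\mathcal E=i\p_tU+\Delta U-f(U)$ is bounded in every $\Sigma^N$, uniformly in $t$ and $\tau$.

\subsection{Error estimates}
We seek an exact solution $u=U+e^{i\phi}v$ with $v(0)=0$. Put $\varkappa(x)=\kappa(\ln(1/\rho(x)))$. The equation for $v$ is
\begin{equation}\label{err}
\cL v:=i\p_tv+\Delta v+2i\nabla\phi\cdot\nabla v-\varkappa\RE v=cv+\cN(v)-e^{-i\phi}\mathcal E,
\end{equation}
where $\cN(v)=e^{-i\phi}\big(f(U+e^{i\phi}v)-f(U)-f'(U)e^{i\phi}v\big)$ and
\[
cv=\Big(\p_t\phi+|\nabla\phi|^2-i\Delta\phi+\p f(U)-\frac\varkappa2\Big)v+\Big(e^{-2i\phi}\bar\p f(U)-\frac\varkappa2\Big)\bar v .
\]
We split $c=c^0+c^1$, with
\[
c^1=c\sum_{m>m_0}\mathbf 1_{I_m}(t)\,\chi\big(q^6(x-X_m)/(2R_m)\big).
\]
For $t\in I_m$, the coefficient $c^1$ is supported in $Q_m$, and for large $m$,
\begin{equation}\label{c1}
|c^1|\lesssim\kappa_m,\qquad |\p_x^\beta c^1|\lesssim k_m^{|\beta|+1}.
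\end{equation}

The coefficient $c$ reduces to $|\nabla\phi|^2-i\Delta\phi\in S^{-2}$ when $U=\rho e^{i\phi}$ and $P=0$. By Lemma \ref{geo}(iii), on the support of $c^0$ the tubes are outside the holes. There, $P/\rho$ and the oscillating part of $A_\tau/\rho$ satisfy the estimates of $S^{-3/2}$. The mean of $(A_\tau-A^0)/\rho$ lies in $S^{-1/2}$. A derivative of a phase costs at most $\jx^{1+\delta}$. Therefore
\begin{equation}\label{c0}
|\p_x^\beta c^0|\lesssim\jx^{-1/3+(|\beta|-1)_+}.
\end{equation}

The potential $\varkappa$ is unbounded, and we use its sign through the norms
\[
\|v\|_*^2=\int\Big(|\nabla v|^2+\varkappa(\RE v)^2+\jx^{-1/2}|v|^2\Big)dx,\qquad
\|v\|_{(s)}=\sum_{|\beta|+|\gamma|\le s}\|x^\beta\p^\gamma v\|_* .
\]
Note that $\|v\|_{(s)}$ controls $\|\jx^{s-1/4}v\|$, and also $\|x^\beta\p^\gamma v\|$ for $|\beta|+|\gamma|\le s+1$ and $\gamma\ne0$. In particular $\|v\|_{\Sigma^{s-1}}\lesssim\|v\|_{(s)}\lesssim\|v\|_{\Sigma^{s+1}}$.

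\begin{lemma}\label{lin}
Let $s\ge4h+4d$ be an integer.

{\rm(i)} The problem $\cL v=c^0v+F$ is well posed for the norm $\|\cdot\|_{(s)}$, and
\[
\frac d{dt}\|v\|_{(s)}\le C_s\big(\|v\|_{(s)}+\|F\|_{\Sigma^{s+1}}\big).
\]

{\rm(ii)} For $|\gamma|\le(s+1)/2$, we have $|\p^\gamma v|\le C_s\jx^{-h-2}\|v\|_{(s)}$. There is $\delta_s>0$ such that, if $\|v\|_{(s)},\|w\|_{(s)}\le\delta_s$, then $|v|\le|U|/2$ and
\[
\|\cN(v)-\cN(w)\|_{\Sigma^{s+1}}\le C_s\|v-w\|_{(s)},\qquad |\cN(v)-\cN(w)|\le C_s|v-w| .
\]
\end{lemma}

\begin{proof}
(i) The equation $i\p_tv+\Delta v=\varkappa\RE v$ conserves $\int(|\nabla v|^2+\varkappa(\RE v)^2)$. The derivative of the last term in $\|v\|_*^2$ is bounded by a multiple of
\[
\int\jx^{-3/2}|v||\nabla v|+\jx^{-1/2}\varkappa|\RE v||v|\lesssim\|v\|_*^2,
\]
because $\varkappa$ grows only like a power of $\ln\jx$. The transport term contributes $O(\|v\|_*^2)$ after integration by parts, since $\nabla\phi,\nabla\varkappa\in S^{-1}$ and $\varkappa\gtrsim1$. Thus $\cL v=F$ implies
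\[
\frac d{dt}\|v\|_*\lesssim\|v\|_*+\|iF\|_* .
\]

We apply this to $x^\beta\p^\gamma v$ with $|\beta|+|\gamma|\le s$. Multiplication of $v$ or $\bar v$ by a function which is $O(\jx^{-1/3})$, together with its gradient, is bounded for $\|\cdot\|_*$. This handles the commutators with $\varkappa$ and $\nabla\phi\cdot\nabla$. It also handles $x^\beta\p^\gamma(c^0v)$: by \eqref{c0}, each derivative falling on $c^0$ is exchanged for one power of $\jx$. The commutator with $\Delta$ produces terms $w=x^{\beta'}\p^{\gamma'}v$ of total order at most $s$, in which either $\gamma'\ne0$ or the order is at most $s-2$. For these,
\[
\|iw\|_*\lesssim\|w\|_*+\|\jx w\|\lesssim\|v\|_{(s)} .
\]
This proves the estimate. It holds uniformly when $\varkappa$ is replaced by the bounded potentials $\varkappa/(1+\varkappa/j)$, for which solvability is standard. Letting $j\to\infty$ gives existence.

(ii) The pointwise decay follows from the Sobolev embedding, and it gives $|v|\le|U|/2$ by \eqref{U}. The function $\cN$ vanishes to second order at $v=0$, and $|f^{(j)}(z)|\lesssim|z|^{1-j}|\ln|z||^C$ for small $z$. By \eqref{U} and the chain rule, $x^\beta\p^\gamma(\cN(v)-\cN(w))$ is bounded by a finite sum of terms
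\[
\jx^{|\beta|+|\gamma_0|+(j-1)h+\delta}\prod_{l=1}^j|\p^{\gamma_l}v_l|,\qquad j\ge2,\quad \sum_{l=0}^j|\gamma_l|\le|\gamma| .
\]
Here one of the $v_l$ is $v-w$, and the others are $v$ or $w$. Let $|\beta|+|\gamma|\le s+1$. Every factor except the most differentiated one has order at most $(s+1)/2$, and so gains $\jx^{-h-2}$. In the remaining factor, the weight and the number of derivatives add up to at most $s-1+\delta$. Its $L^2$ norm is therefore controlled by $\|\cdot\|_{(s)}$. The case $\beta=\gamma=0$ gives the pointwise Lipschitz bound.
\end{proof}

The term $c^1v$ can amplify the error by a fixed factor on each interval $I_m$. We first remove it, and then restore it using the rapid decay of the solution so obtained.

\begin{proposition}\label{exact}
Let $s\ge4h+4d$ be an integer. There is $T>0$, independent of $\tau$, such that \eqref{err} has a solution $v\in C([0,T];\Sigma^{s-2})$ with $v(0)=0$ and $\|v(t)\|_{(s)}\le\delta_s$.
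\end{proposition}

\begin{proof}
Let $N>s$ be a large integer, to be fixed below. By Lemma \ref{lin} at order $N$ and the contraction principle, the problem
\[
\cL v^0=c^0v^0+\cN(v^0)-e^{-i\phi}\mathcal E,\qquad v^0(0)=0,
\]
has a solution with $\|v^0\|_{(N)}\le\delta_s/2$ on a short time interval. It remains to find $v^1=v-v^0$ such that
\begin{equation}\label{v1}
\cL v^1=c^0v^1+c^1v^1+\cN(v^0+v^1)-\cN(v^0)+c^1v^0 .
\end{equation}
We solve \eqref{v1} for $t\ge\bar t_n$ with $v^1(\bar t_n)=0$. Only finitely many intervals $I_m$ are involved, so Lemma \ref{lin} gives a solution as long as $\|v^1\|_{(s)}\le\delta_s/2$. We now estimate it uniformly in $n$.

Let $t\in I_m$ with $m$ large, and put $K_m=k_m^{(s+1)(s+2)}$. By \eqref{c1} and interpolation,
\[
\|c^1v^1\|_{\Sigma^{s+1}}\lesssim\kappa_m\|v^1\|_{H^{s+1}}+k_m^{s+2}\|v^1\|_{H^s}
\lesssim\kappa_m\|v^1\|_{(s)}+K_m\|v^1\| .
\]
By \eqref{G}, $\varkappa\lesssim\kappa_m$ for $|x|\le K_m$, while $\varkappa\lesssim|x|^2/K_m$ for $|x|\ge K_m$. The $L^2$ estimate for \eqref{v1} therefore gives
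\[
\frac d{dt}\|v^1\|\lesssim\kappa_m\|v^1\|+K_m^{-1}\|v^1\|_{(s)}+\|c^1v^0\| .
\]
Together with Lemma \ref{lin}, this shows that $Y=\|v^1\|_{(s)}+K_m\|v^1\|$ satisfies
\[
Y'\le C_*\kappa_mY+C_*K_m\|c^1v^0\|_{\Sigma^{s+1}}\quad\text{on }I_m,
\]
with $C_*$ \emph{independent of $N$}. Since $k_m^{1/2}\le|x|\le k_m$ on $Q_m$, the last term is at most
\[
C_NK_m\,k_m^{s+2}\,k_m^{-(N-s-2)/2}\le C_Nk_m^{-N/3},
\]
provided $N$ is large in terms of $s$.

When $t$ passes from $I_m$ to $I_{m-1}$, the weight $K_m$ decreases, so $Y$ has no upward jump. Recall that $\kappa_m|I_m|\le2D\ell$, and put $\Lambda=e^{2C_*D\ell}$. We fix $N$ so that also $q^{N/3}\ge2\Lambda$. Then, for $t\in I_m$,
\[
Y(t)\le C_N\sum_{j\ge m}\Lambda^{j-m+1}k_j^{-N/3}\le2\Lambda C_Nk_m^{-N/3}.
\]
This is less than $\delta_s/2$ on $[\bar t_n,T]$, if $T$ is small enough independently of $n$ and $\tau$.

Extend $v^1$ by zero to $[0,\bar t_n]$. By \eqref{v1}, $\p_tv^1$ is bounded in $L^\infty(0,T;L^2)$ uniformly in $n$. A subsequence therefore converges in $C([0,T];\Sigma^{s-2})$ as $n\to\infty$. The limit solves \eqref{v1} and vanishes at $t=0$.
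\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an integer $s\ge4h+4d$, so that $s-2\ge r$. Let $u_\tau=U_\tau+e^{i\phi}v_\tau$ be given by Proposition \ref{exact}. Then $u_\tau\in C([0,T];\Sigma^r)$ solves \eqref{NLS}, and $|u_\tau|\ge|U_\tau|/2>0$. Since $r\ge d+3$, it is a classical solution. It also belongs to $C^1([0,T];L^2)$, which justifies the usual proofs of the three conservation laws.

By Lemma \ref{wkb}, the datum $u_\tau(0)=U_\tau(0)$ does not depend on $\tau$. It has the form $e^\Psi w_0$, where $w_0\in\Sigma^r$ is fixed, continuous and nowhere zero. As $\Psi$ ranges over $C_c^\infty(\R^d;\mathbb C)$, these data are dense in $L^2$.

Finally, $|v_\tau|\lesssim\jx^{-h-2}=\jx^{-\sigma-1}$ by Lemma \ref{lin}(ii). For large $m$, the point $(\bar t_m,x_m)$ lies in no tube other than $\cS_m$, and $\Psi(x_m)=0$. Lemma \ref{wkb} then gives
\[
|u_\tau-u_{\tau'}|(\bar t_m,x_m)=|\tau-\tau'|\,|a_m^*(\bar t_m,x_m)|+O\big(k_m^{-\sigma-1/4}\big).
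\]
By Lemma \ref{chain}(ii), this is positive for all large $m$ when $\tau\ne\tau'$. Since $\bar t_m\to0$, the theorem follows.
\end{proof}

\section{Conclusion}\label{sec4}
For defocusing nonlinearities of logarithmic type on $\R^d$, $d\ge3$, the Osgood condition marks exactly the range in which smooth solutions are unique and are recovered by regularization. This range contains the LogSE and extends to the square of the logarithm. Beyond it, no finite amount of smoothness or decay restores uniqueness, and neither do the conservation laws or the absence of zeros. No approximation method can then converge to every smooth solution.

Sufficiency holds in every dimension and for both signs of $\lambda$, but we have not proved necessity for $d\le2$, for $\lambda<0$, or on bounded domains. The construction uses three orthogonal directions to keep the tubes thin and disjoint, the defocusing sign in Lemma \ref{lin}, and unbounded space to place the holes.

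\begin{thebibliography}{99}
\bibitem{BCST} W.~Bao, R.~Carles, C.~Su and Q.~Tang, \emph{Error estimates of a regularized finite difference method for the logarithmic Schr\"odinger equation}, SIAM J. Numer. Anal., 57 (2019); arXiv:1803.10068.
\bibitem{BFM} W.~Bao, Y.~Feng and Y.~Ma, \emph{Regularized numerical methods for the nonlinear Schr\"odinger equation with singular nonlinearity}, arXiv:2210.16361.
\bibitem{BM} I.~Bia{\l}ynicki-Birula and J.~Mycielski, \emph{Nonlinear wave mechanics}, Ann. Physics, 100 (1976).
\bibitem{CDS} R.~Carles, E.~Dumas and C.~Sparber, \emph{Multiphase weakly nonlinear geometric optics for Schr\"odinger equations}, SIAM J. Math. Anal., 42 (2010).
\bibitem{CG} R.~Carles and I.~Gallagher, \emph{Universal dynamics for the defocusing logarithmic Schr\"odinger equation}, Duke Math. J., 167 (2018).
\bibitem{CHO} R.~Carles, M.~Hayashi and T.~Ozawa, \emph{Low regularity solutions to the logarithmic Schr\"odinger equation}, arXiv:2311.01801.
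\bibitem{Caz} T.~Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CH} T.~Cazenave and A.~Haraux, \emph{\'Equations d'\'evolution avec non lin\'earit\'e logarithmique}, Ann. Fac. Sci. Toulouse Math. (5), 2 (1980).
\bibitem{CDP} A.~Cheskidov, M.~Dai and S.~Palasek, \emph{Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier--Stokes equations}, arXiv:2511.09556.
\bibitem{Christ} M.~Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.
\bibitem{CP} M.~P. Coiculescu and S.~Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.
\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math., 181 (2010).
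\bibitem{CK} R.~Colombo and A.~Kumar, \emph{Sharpness of the Osgood criterion for the continuity equation with divergence-free vector fields}, arXiv:2601.12096.
\bibitem{Gre} E.~Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math., 53 (2000).
\bibitem{Hay} M.~Hayashi, \emph{Uniqueness of solutions for the logarithmic Schr\"odinger equation}, arXiv:2503.20531.
\bibitem{HO} M.~Hayashi and T.~Ozawa, \emph{The Cauchy problem for the logarithmic Schr\"odinger equation revisited}, arXiv:2309.01695.
\bibitem{JMR} J.-L. Joly, G.~M\'etivier and J.~Rauch, \emph{Coherent and focusing multidimensional nonlinear geometric optics}, Ann. Sci. \'Ecole Norm. Sup. (4), 28 (1995).
\bibitem{LLT} K.~L. Liss, K.~Luan and C.~Tan, \emph{Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport}, arXiv:2611.24784.
\bibitem{Peng} Q.~Peng, \emph{Sharp non-uniqueness of singular solutions to the one-dimensional periodic cubic nonlinear Schr\"odinger equation}, arXiv:2608.07866.
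\bibitem{Sus} H.~Susanto, \emph{New logarithmic power nonlinear Schr\"odinger equations with super-Gaussons}, arXiv:2602.10263.
\end{thebibliography}
\end{document}
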